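\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Cor}[prop]{Corollary}
\newtheorem*{prob}{Main Question}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{dilcor}{Dilation with a Lipschitz bound}
\newtheorem*{stthm}{Ranks of stable classes}
\newtheorem*{perthm}{Ranks of periodic families}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\title{Rank of the derivative vs. homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an additive error of one, the least rank of the derivative of a $C^1$ or Lipschitz map in any homotopy class of maps between closed manifolds. The answer is given by a lifting problem in homotopy theory. For a non-zero stable class of maps from $S^{n+d}$ to $S^n$, we prove that the least rank is $n/\lambda + O(1)$, where $\lambda$ is an integer depending only on the class.
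\end{abstract}

\maketitle

\section{Introduction}

A $C^1$ map has {\it rank at most $r$} if its derivative has rank at most $r$ at every point. For a Lipschitz map we require this almost everywhere. An equivalent condition is that the $(r+1)$-dilation $\Dil_{r+1}$ vanishes: every $(r+1)$-dimensional surface is crushed to a set of volume zero. This paper is about the homotopy classes that contain such maps.

A $C^\infty$ map to $S^n$ of rank less than $n$ misses a point by Sard's theorem, so it is null-homotopic. Maps that are only $C^1$ behave differently. Kaufman \cite{K} built a $C^1$ map of rank one from a cube onto a square. Wenger and Young \cite{WY} adapted his construction to show that every double suspension in $\pi_m(S^n)$, $m>n$, contains a Lipschitz map of rank $n-1$. Goldstein, Haj{\l}asz and Pankka \cite{GHP} then found homotopically non-trivial $C^1$ maps of rank $n-1$.

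There are also obstructions. By an inequality of Gromov \cite{Gr}, a map $S^{2n-1} \to S^n$ with non-zero Hopf invariant has rank $n$ somewhere. In his study of $k$-dilation, Guth \cite{Gu} used Steenrod squares to show that a non-trivial map $S^{n+1} \to S^n$ has rank greater than $n/2$ somewhere. He posed the general problem, for spheres, in Section 13.2 of that paper.

\begin{prob} Which homotopy classes contain a map of rank at most $r$?
\end{prob}

The constructions above lower the rank by only one, and the obstructions apply only to special classes. We answer the question for all classes and all closed manifolds, up to an error of one in $r$.

The answer involves the following space. Let $K$ be a finite simplicial complex. We build a space $K_{[r]}$ together with a projection to $K$, starting with the $r$-skeleton of $K$ and working upward. Let $\sigma$ be a simplex of dimension $j>r$, and suppose that the space over $\partial \sigma$ has been built. We do not attach a $j$-cell. Instead, we attach cells of dimension greater than $j$ so as to kill the homotopy groups of this space in all degrees $\ge j$, and we project the new cells into $\sigma$. For example, each $(r+1)$-simplex is replaced by a copy of $K(\mathbb{Z},r)$, attached along the boundary sphere. This is a variant of the Edwards--Walsh resolution from dimension theory (\cite{W}, \cite{D2}), in which one kills all the groups in degrees above $r$. Throughout the paper, ``lifts'' means ``lifts up to homotopy''.

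\begin{mthm} Let $X$ and $Y$ be closed smooth manifolds, let $K$ be any smooth triangulation of $Y$, and let $r \ge 1$.
\begin{enumerate}
\item If $F: X \to Y$ is a Lipschitz map of rank at most $r$, then $F$ lifts to $K_{[r]}$.
\item If a continuous map $F: X \to Y$ lifts to $K_{[r]}$, then $F$ is homotopic to a $C^1$ map of rank at most $r+1$.
\end{enumerate}
\end{mthm}

For a homotopy class $a$, let $\rk(a)$ be the least rank of a $C^1$ map in $a$. Let $\rho(a)$ be the least $r \ge 1$ for which $a$ lifts to $K_{[r]}$. If $X$ is connected and $a$ is non-trivial, the theorem says that
$$ \rho(a) \le \rk(a) \le \rho(a) + 1. $$
The same bounds hold for the least rank of a Lipschitz map. The number $\rho(a)$ is defined without any geometry, and a single triangulation suffices, however coarse. For $Y = S^n$ we always take $K = \partial \Delta^{n+1}$. A class in $\pi_m(S^n)$ then has $\rho \le r$ exactly when it lies in the image of $\pi_m(K_{[r]})$.

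The main problem of \cite{Gu} is to decide which classes contain maps of arbitrarily small $k$-dilation. Guth also asked what happens when the Lipschitz constants are required to stay bounded. In that case we get the answer for all but one value of $k$.

\begin{dilcor} Let $a$ be a non-trivial class of maps between closed connected Riemannian manifolds, and let $k \ge 2$. If $k \ge \rho(a)+2$, then $a$ contains a sequence of $C^1$ maps with uniformly bounded Lipschitz constants and with $\Dil_k \to 0$. If $k \le \rho(a)$, then it does not.
\end{dilcor}

The lifting problem can be studied with standard tools. Guth's threshold for maps $S^{n+1} \to S^n$ occurs at half the dimension. We show that for every stable class, the rank has a threshold at a unit fraction of the dimension.

\begin{stthm} Let $\alpha$ be a non-zero element of the stable homotopy group $\pi_d^s$, with $d \ge 1$. There is an integer $\lambda = \lambda(\alpha) \ge 2$ with the following property. If $a \in \pi_{n+d}(S^n)$ stabilizes to $\alpha$, then
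$$ \rk(a) \ge \frac{n+2}{\lambda} - 1, $$
and if $n$ is sufficiently large, then also
$$ \rk(a) \le \frac{n+d-2}{\lambda} + 3. $$
If $\alpha$ has finite Adams filtration $s$ at some prime, then $\lambda \le s+1$.
\end{stthm}

For example, $\lambda = 2$ for the suspended Hopf maps, and for the first $p$-torsion class at each odd prime $p$. At the other extreme, periodic families eventually have a rank that does not depend on the dimension of the sphere.

\begin{perthm} For each prime $p$ and each $h \ge 1$ there is a constant $R(p,h)$ with the following property. Let $V$ be a finite simply connected complex of type $h$ whose reduced homology is $p$-torsion. Let $v: \Sigma^e V \to V$ be a $v_h$ self-map, and let $f: V \to S^n$ be any map. If $t$ is sufficiently large, then every composition
$$ S^m \longrightarrow \Sigma^{te} V \xrightarrow{\ v^t\ } V \xrightarrow{\ f\ } S^n $$
is homotopic to a $C^1$ map of rank at most $R(p,h)$.
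\end{perthm}

It follows that $\lambda$ takes infinitely many values (Corollary \ref{unbounded}).

We do not decide between the two values $\rho(a)$ and $\rho(a)+1$, and we do not solve the $k$-dilation problem without a Lipschitz bound.

\subsection{On the proof of the main theorem}

Part (1) is short. The image of a $j$-dimensional polyhedron misses a point in each $j$-simplex, so it can be pushed off all the $j$-simplices. We repeat this one dimension at a time.

Part (2) is an h-principle, and it is the main work. Its analytic ingredient is the construction of Kaufman and Wenger--Young. Consider a map from the boundary of a $d$-cube to a $j$-simplex. Suppose that it is homotopic, through maps of low rank, to the sum of $q^j$ copies of itself, each shrunk by a factor $q$. We place the homotopy on a cube with $q^j$ holes, fill each hole with a small copy of the same picture, and iterate. If $d>j$, the holes can have size much larger than $1/q$, and the limit is a $C^1$ filling. The cells that we added to make $K_{[r]}$ satisfy $d>j$.

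The difficulty is the hypothesis. Subdividing a simplex does not act additively on attaching maps, because Whitehead products appear. Moreover, once $j>r+1$, the map on the boundary is already a fractal, and it has to be subdivided at the same time.

The new idea is to trade one unit of rank for a group structure. A simplex can be swept out by a family of paths between two of its vertices. We let the cells of $K_{[r]}$ parametrize such families, which raises the rank from $r$ to $r+1$. Paths can be multiplied, and Kan's loop group expresses a subdivided simplex as a product of small ones. In this setting subdivision is additive. Every obstruction is then a fixed vector of a linear operator, and the Kaufman--Wenger--Young construction shows that this operator has no non-zero fixed vectors. As in the work of Berdnikov, Guth and Manin \cite{BGM} on Lipschitz self-maps, the induction over skeleta has to carry along a homotopy from the map to its own refinement.

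\subsection{On the proofs of the applications}

Replacing each vertex of a simplex by a block of vertices shows that $\rho/n$ converges under suspension. Next we show that a single suspension cannot raise $\rho$ above $r$ unless $n$ is close to a multiple of $r$. Roughly speaking, the obstructions are $i$-fold Whitehead products of $r$-spheres, and such a product involves about $ir$ vertices. Together, these facts force the limit of $n/\rho$ to be an integer. The result on periodic families uses the fact that Eilenberg--MacLane spaces are invisible to periodic homotopy theory. Dranishnikov \cite{D1} used the analogous fact about $K$-theory to solve Aleksandrov's problem on cohomological dimension.

\subsection{Outline of the paper}

Section \ref{thin} gives the basic properties of $K_{[r]}$. Section \ref{lower} proves part (1) of the main theorem. Section \ref{selfsim} contains the self-similar construction, and Section \ref{hprin} proves part (2). The latter uses standard facts about simplicial groups, all of which are in \cite{GJ}. Sections \ref{susp}, \ref{stable} and \ref{periodic} contain the applications to spheres. Section \ref{open} lists open problems.

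\section{Basic facts about thin complexes} \label{thin}

Fix $r \ge 1$. We identify a simplex with its set of vertices, so that $\dim \sigma = |\sigma|-1$. The {\it carrier} of a point in a simplicial complex is the smallest simplex containing it.

A {\it complex over $K$} is a CW complex $Z$ in which each cell $e$ is labelled by a simplex $\ell(e)$ of $K$. We require that for each $\sigma$, the cells labelled by $\sigma$ and its faces form a subcomplex $Z_\sigma$. Working one cell at a time, we can find a projection $\pr: Z \to K$ that sends each $Z_\sigma$ into $\sigma$. Any two projections are joined by a straight-line homotopy.

\begin{itemize}
\item $Z$ is {\it $r$-thin} if $\dim e > \dim \ell(e)$ whenever $\dim \ell(e) > r$.
\item $Z$ is {\it $r$-full} if $Z_\sigma$ is contractible when $\dim \sigma \le r$, and $\pi_i(Z_\sigma) = 0$ for all $i \ge \dim \sigma$ when $\dim \sigma > r$.
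\end{itemize}

The complex $K_{[r]}$ is both $r$-thin and $r$-full.

\begin{lemma} \label{univ} If $Z$ is $r$-thin and $Z'$ is $r$-full, then there is a map $Z \to Z'$ sending each $Z_\sigma$ into $Z'_\sigma$. It commutes with the projections up to homotopy.
\end{lemma}

\begin{proof} The obstruction to extending over a cell $e$ with label $\sigma$ lies in $\pi_{\dim e - 1}(Z'_\sigma)$, which vanishes. The composition $Z \to Z' \to K$ is a projection for $Z$.
\end{proof}

So a map lifts to $K_{[r]}$ if and only if it lifts to some $r$-thin complex. In that case it lifts to every $r$-full complex. In particular, it lifts to $K_{[r+1]}$. We will use a model that is functorial.

\begin{lemma} \label{functor} There is a functor $G$ from non-empty finite sets to CW complexes and cellular maps with the following properties. Each $G(\tau)$ is an $r$-thin and $r$-full complex over the simplex $\tau$. For $\sigma \subset \tau$, the map $G(\sigma) \to G(\tau)$ is an isomorphism onto $G(\tau)_\sigma$. The projections $G(\tau) \to \tau$ can be chosen to be natural.
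\end{lemma}

\begin{proof} Write $[j] = \{0, \dots, j\}$. We start with the empty functor and enlarge it in countably many stages. At each stage we consider all cellular maps $a: S^{i-1} \to G([j])$ such that either $j \le r$ or $i > j$. (We allow $i = 0$, with $S^{-1}$ empty.) For each such $a$ and each map of sets $\phi: [j] \to \tau$, we attach an $i$-cell $e_{a,\phi}$ to $G(\tau)$ along $G(\phi) \circ a$. We label this cell by the image of $\phi$. A map $\psi: \tau \to \tau'$ sends $e_{a,\phi}$ to $e_{a, \psi \phi}$. Let $G$ be the union of all the stages.

The statement about $\sigma \subset \tau$ is immediate. If the label of $e_{a,\phi}$ has dimension $k>r$, then $j \ge k > r$, and so $i > j \ge k$. Hence $G(\tau)$ is thin. Every map from a sphere lands in a finite stage, so $G(\tau)$ is full. To get natural projections, we extend the projection over $e_{a, \mathrm{id}}$, and then transport it to $e_{a,\phi}$ by the simplicial map $\phi$.
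\end{proof}

For a simplicial complex $K$, let $G(K)$ be the union of the $G(\sigma)$ over the simplices of $K$. It is thin and full, and it is functorial for simplicial maps. We write $G^j = G([j])$ and $\partial G^j = G(\partial \Delta^j)$.

Over the $r$-skeleton of $K$ the projection is a homotopy equivalence, since all the pieces $G(\sigma)$ there are contractible. The remaining cells have dimension at least $r+2$. So $G(K) \to K$ is $r$-connected. In particular, $G(K)$ is $(r-1)$-connected when $K$ is a simplex or a cone.

Finally, we record a device that will be used three times. On a triangulated space, take a partition of unity $\{\chi_w\}$ indexed by the vertices, where $\chi_w$ has compact support in the open star of $w$. Define
\begin{equation} \label{theta}
\theta(x) = \sum_w \chi_w(x) \, w .
\end{equation}
If $x$ lies in the support of $\chi_w$, then $w$ is a vertex of the carrier of $x$. So $\theta$ sends a whole neighborhood of $x$ into the carrier of $x$. In particular, $\theta$ preserves each simplex and is homotopic to the identity.

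\section{The lower bound for the rank} \label{lower}

Let $P$ be a compact polyhedron. We call a continuous map $f: P \to K$ {\it $r$-null} if, for each $j>r$, every subpolyhedron of dimension at most $j$ has an image of $j$-dimensional Hausdorff measure zero. This property survives composition with a Lipschitz map defined on the image of $f$.

\begin{lemma} \label{null} Triangulate $X$ and $Y$ smoothly. A Lipschitz map $F: X \to Y$ of rank at most $r$ is $r$-null.
\end{lemma}

\begin{proof} By the area formula, it suffices to show that the restriction of $F$ to each small simplex has rank at most $r$ almost everywhere. We work in charts. By Fubini's theorem, this holds for almost every small translate of the simplex. Choose such translates converging to the simplex. The corresponding restrictions of $F$ converge uniformly and have bounded Lipschitz constants. Under this type of convergence, the minors of the derivative converge weakly. So the minors of size $r+1$ vanish in the limit.
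\end{proof}

\begin{lemma} \label{pushing} Suppose that $P$ is triangulated and that $f: P \to K$ is $r$-null. Then $P$ has a cell decomposition refining the triangulation, and a labelling that makes it an $r$-thin complex over $K$. The labelling can be chosen so that $\ell(e)$ lies in the carrier of $f(x)$ for every $x$ in the closed cell $e$.
\end{lemma}

\begin{proof} We use induction on $j = \dim K$. Take a Lipschitz partition of unity on $K$ as in (\ref{theta}), and subdivide $P$ finely. For a simplex $s$ of the subdivision, let $\ell(s)$ be the set of vertices $w$ such that $\chi_w$ is non-zero somewhere on $f(s)$. If the subdivision is fine enough, then $f(s)$ lies in the open star of each such $w$. So $\ell(s)$ is a face of the carrier of $f(x)$ for every $x \in s$. The labels increase with $s$, and $\theta \circ f$ maps $s$ into $\ell(s)$. If $j \le r$, we are done.

Suppose that $j>r$, and let $P'$ be the $j$-skeleton of the subdivision. The compact set $\theta \circ f(P')$ has $j$-dimensional measure zero, so it misses an interior point of each $j$-simplex of $K$. We project radially from these points, and get an $r$-null map $f'$ from $P'$ to the $(j-1)$-skeleton of $K$. This map still sends each $s$ into $\ell(s)$.

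Apply the inductive hypothesis to $f'$, and use the resulting cells and labels on $P'$. A cell contained in $s$ receives a label contained in $\ell(s)$. We keep the simplices $s$ of dimension greater than $j$ as they are, with their labels $\ell(s)$. For these we have $\dim s > j \ge \dim \ell(s)$. So the resulting complex is thin, and it has the stated property.
\end{proof}

\begin{proof}[Proof of part (1) of the main theorem] By the two lemmas, $X$ becomes an $r$-thin complex over $K$ whose projection sends each point $x$ into the carrier of $F(x)$. So the projection is homotopic to $F$. It lifts to $K_{[r]}$ by Lemma \ref{univ}.
\end{proof}

This also proves the negative half of the statement about dilation. Suppose that the maps $F_i$ in a class $a$ are uniformly Lipschitz, with $\Dil_k(F_i) \to 0$. A subsequence converges uniformly to a Lipschitz map in $a$. By the weak convergence of minors, the limit has rank at most $k-1$, and so $\rho(a) \le k-1$. The positive half follows from part (2), using a constant sequence.

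\section{Self-similar fillings} \label{selfsim}

Let $U$ be a simplex or the manifold $Y$. We call a map from a compact polyhedron to $U$ {\it admissible} if, for some triangulation, it is $C^1$ and has rank at most $r+1$ on each closed simplex. Admissible maps can be glued together, precomposed with PL maps, and postcomposed with smooth maps.

Let $\cR(U)$ be the simplicial set of admissible maps $\Delta^k \to U$. It is a Kan complex, because a simplex has a PL retraction onto each horn. A simplicial map from a triangulated polyhedron to $\cR(U)$ is the same thing as an admissible map to $U$. So extension and homotopy problems in $\cR(U)$ are exactly the corresponding problems for admissible maps.

Let $\sigma$ be a simplex. The straight-line contraction of an admissible map $P \to \sigma$ is admissible if $\dim P \le r$ or $\dim \sigma \le r+1$. So $\cR(\sigma)$ is always simply connected, and it is contractible if $\dim \sigma \le r+1$.

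For the rest of this section we fix the following data.
\begin{itemize}
\item Affine maps $A_1, \dots, A_N: \sigma \to \sigma$ with Lipschitz constant at most $\mu$.
\item Disjoint closed cubes $B_1, \dots, B_N$ in the interior of the unit cube $I^d$, with side length $\nu > \mu$. We assume $d \ge 3$.
\item Similarities $\beta_i: I^d \to B_i$, with orientations $\epsilon_i = \pm 1$.
\end{itemize}
Let $E$ be $I^d$ with the interiors of the $B_i$ removed. The next lemma is the construction of \cite{K} and \cite{WY}. A $C^1$ version of that construction was first given in \cite{GHP}.

\begin{lemma} \label{fixed} Let $u: E \to \sigma$ be an admissible map with $u \circ \beta_i = A_i \circ u$ on $\partial I^d$ for each $i$. For a map $g: I^d \to \sigma$ that equals $u$ on $\partial I^d$, define $Tg$ to be $u$ on $E$ and $A_i \circ g \circ \beta_i^{-1}$ on $B_i$. Then there is an admissible $g$ such that $Tg$ is admissibly homotopic to $g$ relative to $\partial I^d$.
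\end{lemma}

\begin{proof} Triangulate $E$ so that $u$ is $C^1$ on each simplex and each $\beta_i$ is a simplicial isomorphism from $\partial I^d$ to $\partial B_i$. For a word $J = (i_1, \dots, i_l)$, let $\beta_J$ and $A_J$ be the corresponding compositions. The sets $\beta_J(E)$ tile the complement of a compact set $C$, and they give this complement a locally finite triangulation. Let $E_l$ be the union of the tiles with $|J| < l$.

Define $g_\infty = A_J \circ u \circ \beta_J^{-1}$ on $\beta_J(E)$. Since $\mu<1$, this map extends continuously over $C$, and it sends $\beta_J(I^d)$ into $A_J(\sigma)$. We have $T g_\infty = g_\infty$. However, $g_\infty$ has infinitely many creases, and we have to remove all but finitely many of them.

For each vertex $w$, let $b_w$ be its barycentric coordinate function. If $w \notin \partial I^d$, choose a smooth function $\chi_w \ge 0$ that has compact support in the open star of $w$ and is positive where $b_w \ge 1/(d+1)$. We make these choices for the vertices of $E$, and then require $\chi_{\beta_i w} = \chi_w \circ \beta_i^{-1}$. For $l \ge 1$, put $c_w = b_w$ if $w \in E_l$ and $c_w = \chi_w$ otherwise, and define
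$$ \theta_l = \frac{\sum_w c_w \, w}{\sum_w c_w}. $$
We extend $\theta_l$ by the identity on $C$. This map is the identity on $E_l$, and it restricts to a smooth self-map of each closed simplex. Set $g = g_\infty \circ \theta_1$. Since $\theta_2 \circ \beta_i = \beta_i \circ \theta_1$, we have $Tg = g_\infty \circ \theta_2$.

We check that $g$ is admissible. It is $C^1$ of rank at most $r+1$ on each of the finitely many simplices of $E_2$. Now consider a cube $\beta_{i} \beta_{i'}(I^d)$. On this cube, $\theta_1$ involves only the smooth functions $\chi_w$. As in (\ref{theta}), each point outside $C$ has a neighborhood that is mapped smoothly into a single simplex. So away from $C$, the map $g$ is $C^1$ and has rank at most $r+1$ on this cube. By self-similarity, $|dg| \le \mathrm{const} \cdot (\mu/\nu)^{|J|}$ on $\beta_J(E)$.

Let $x \in C$ and $y \ne x$, and let $J$ be the longest word such that both points lie in $\beta_J(I^d)$. Then $|x-y| \ge \mathrm{const} \cdot \nu^{|J|}$, while $|g(x) - g(y)| \le \mu^{|J|} \operatorname{diam} \sigma$. As $y \to x$, we have $|J| \to \infty$. So $dg(x) = 0$, and $dg$ is continuous at $x$. Hence $g$ is admissible.

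Finally, $\theta_1$ and $\theta_2$ agree on $\partial I^d$ and outside of $E_3$, and both preserve each simplex. So $g_\infty \circ ((1-t)\theta_1 + t \theta_2)$ is an admissible homotopy from $g$ to $Tg$.
\end{proof}

Since $\cR(\sigma)$ is simply connected, the maps $A_i$ act on its homotopy groups without reference to a base point. We define the operator
\begin{equation} \label{defD}
D = 1 - \sum_{i=1}^N \epsilon_i (A_i)_* .
\end{equation}

\begin{lemma} \label{invert} The operator $D$ is injective on $\pi_{d-1} \cR(\sigma)$ and surjective on $\pi_d \cR(\sigma)$.
\end{lemma}

\begin{proof} Let $a: \partial I^d \to \sigma$ be an admissible map with $D[a] = 0$. Define $u$ to be $a$ on $\partial I^d$ and $A_i \circ a \circ \beta_i^{-1}$ on $\partial B_i$. The obstruction to extending $u$ over $E$ is $D[a]$, so an admissible extension exists. The map $g$ from Lemma \ref{fixed} extends $a$ over $I^d$, and so $[a]=0$.

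Now let $b \in \pi_d \cR(\sigma)$, and fix $x_0 \in \sigma$. Choose an admissible $u$ that equals $x_0$ on $\partial I^d$ and $A_i x_0$ on $\partial B_i$, and that represents $b$ when the holes are filled by constants. For every admissible $g$ with boundary value $x_0$, we have $[Tg] = b + \sum \epsilon_i (A_i)_* [g]$. So the map $g$ from Lemma \ref{fixed} satisfies $D[g] = b$.
\end{proof}

\section{An h-principle for the rank} \label{hprin}

In this section we prove part (2) of the main theorem. Let $n = \dim K$.

\subsection{Subdivision}

We use the model $\Delta^j = \{ 1 \ge t_1 \ge \dots \ge t_j \ge 0 \}$. Let $q = 3^{n+1}$. The hyperplanes $q t_a \in \mathbb{Z}$ and $q(t_a - t_b) \in \mathbb{Z}$ cut $\Delta^j$ into $q^j$ simplices. This is the edgewise subdivision. The vertices of each small simplex are totally ordered by comparing coordinates. The standard face inclusions $\delta^i: \Delta^{j-1} \to \Delta^j$ respect the subdivisions and the orders.

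For each simplex $\tau$ of the subdivision, let $A_\tau: \Delta^{\dim \tau} \to \Delta^j$ be its order-preserving affine parametrization. For the $N = q^j$ simplices of top dimension, these maps are similarities of ratio $1/q$. We call them $A_1, \dots, A_N$, and we let $\epsilon_i$ be their orientations. From now on, $D$ denotes the operator (\ref{defD}) for these maps.

Suppose that $j \le n$ and $d \ge j+1$. A grid with $3^n$ divisions on each side cuts $I^d$ into $3^{nd} \ge q^j$ cubes. The concentric cubes of half the size are disjoint, and their side length is greater than $1/q$. So Lemma \ref{invert} applies to $\cR(\Delta^j)$ for every $d \ge \max(j+1,3)$.

\subsection{Thin families of paths}

We use the loop groupoid of Dwyer and Kan (\cite{DK}; see also Section V.7 of \cite{GJ}). This is a functor from simplicial sets $Z$ to simplicial groupoids $\mathcal{G} Z$ whose objects are the vertices of $Z$. There are natural weak equivalences
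\begin{equation} \label{zigzag}
Z \longrightarrow \overline{W} \mathcal{G} Z \longleftarrow \operatorname{diag} N \mathcal{G} Z ,
\end{equation}
where $N$ denotes the nerve. For the second map, see \cite{CR}.

Let $\cH(\sigma)$ be the geometric realization of $\mathcal{G} \cR(\sigma)$. It is a topological groupoid, whose objects are the points of $\sigma$ with the discrete topology. We write $N_k \cH(\sigma)$ for its space of strings of $k$ composable arrows, and $B \cH(\sigma)$ for its classifying space. By (\ref{zigzag}), $B\cH(\sigma)$ is naturally weakly equivalent to $|\cR(\sigma)|$.

Define a simplicial set $\cS(\sigma)$ by
$$ \cS(\sigma)_k = \{ \text{continuous maps } G^k \to N_k \cH(\sigma) \} . $$
An order-preserving map $\phi: [k'] \to [k]$ acts by $x \mapsto \phi^* \circ x \circ G(\phi)$. The construction is functorial for affine maps between simplices.

To compute the homotopy groups of $\cS(\sigma)$, fix a point $x_0 \in \sigma$. Let $H$ be the topological group of arrows from $x_0$ to itself. Then $\pi_k H = \pi_{k+1} \cR(\sigma)$, and in particular $H$ is connected. Let $\Gamma$ be the simplicial group given by
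$$ \Gamma_k = \{ \text{continuous maps } G^k \to H \}. $$
Choose an arrow from $x_0$ to each object. Since $G^k$ is connected, these choices identify $\cS(\sigma)_k$ with $\sigma^{k+1} \times (\Gamma_k)^k$. The first factor is a contractible Kan complex. The second is the diagonal of the nerve of $\Gamma$. It is the quotient of the contractible simplicial group $k \mapsto (\Gamma_k)^{k+1}$ by the diagonal subgroup $\Gamma$. Therefore $\cS(\sigma)$ is a connected Kan complex, and
$$ \pi_{k+1} \cS(\sigma) = \pi_k \Gamma . $$

The next lemma is the only place in the construction where thinness is used.

\begin{lemma} \label{key} Let $j \le n$. The complex $\cS(\Delta^j)$ is simply connected. If $j \le r+1$, it is contractible. If $j \ge r+2$, then $D$ is injective on $\pi_{j-1} \cS(\Delta^j)$ and surjective on $\pi_j \cS(\Delta^j)$.
\end{lemma}

\begin{proof} A simplicial map $\partial \Delta^k \to \Gamma$ is the same as a continuous map $\partial G^k \to H$. It is null-homotopic in $\Gamma$ exactly when it extends to a map $G^k \to H$. By the homotopy extension property, this happens whenever the map $\partial G^k \to H$ is null-homotopic.

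If $j \le r+1$, then $H$ is contractible, and so $\Gamma$ is contractible. In general $H$ is connected and $\partial G^1$ consists of two contractible components, so $\Gamma$ is connected. This proves the first two claims.

Let $j \ge r+2$. The functor induced by $A_i$, conjugated by an arrow from $x_0$ to $A_i x_0$, gives a continuous endomorphism $\alpha_i$ of $H$. On the homotopy groups of $H$ and of $\Gamma$, the map $\alpha_i$ induces $(A_i)_*$. Define a map of spaces $\Theta: H \to H$ by
$$ \Theta(h) = h \cdot \alpha_1(h)^{-\epsilon_1} \cdots \alpha_N(h)^{-\epsilon_N} . $$
It fixes the identity element. By composition, it also acts on $\Gamma$ as a simplicial map. In a topological or simplicial group, multiplication induces addition on homotopy groups. So $\Theta$ induces $D$ on the homotopy groups of both $H$ and $\Gamma$.

By Lemma \ref{invert} with $d = i+1$, the map $\Theta$ is injective on $\pi_{i-1} H$ and surjective on $\pi_i H$ for every $i \ge j$. So the relative homotopy groups of $\Theta: H \to H$ vanish in all degrees $\ge j$. Since $j-1>r$, thinness says that $G^{j-1}$ is obtained from $\partial G^{j-1}$ by attaching cells of dimension $\ge j$. Obstruction theory now gives the following statement.

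\begin{itemize}
\item[$(*)$] Suppose that $a: \partial G^{j-1} \to H$, and that $b: G^{j-1} \to H$ extends $\Theta \circ a$. Then $a$ has an extension $c: G^{j-1} \to H$ such that $\Theta \circ c$ is homotopic to $b$ relative to $\partial G^{j-1}$.
\end{itemize}

An element of $\pi_{j-1} \cS(\Delta^j) = \pi_{j-2} \Gamma$ is represented by a map $a: \partial G^{j-1} \to H$. If $D[a]=0$, then $\Theta \circ a$ extends over $G^{j-1}$. By $(*)$, so does $a$. This proves injectivity.

An element of $\pi_j \cS(\Delta^j) = \pi_{j-1} \Gamma$ is represented by a map $b: G^{j-1} \to H$ that equals $1$ on $\partial G^{j-1}$. Apply $(*)$ with $a=1$ to get $c$. Consider the map $\partial G^j \to H$ that equals $b^{-1} \cdot (\Theta \circ c)$ on one face and $1$ on the others. It is null-homotopic, so it extends over $G^j$. Hence $D[c] = [b]$ in $\pi_{j-1}\Gamma$.
\end{proof}

\subsection{A self-similar family of simplices}

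\begin{prop} \label{section} For $0 \le j \le n$, there is a $j$-simplex $x_j$ of $\cS(\Delta^j)$ such that $d_i x_j = \delta^i_* x_{j-1}$ for all $i$.
\end{prop}

\begin{proof} Given $x_0, \dots, x_j$, let $\phi_j: \Delta^j \to |\cS(\Delta^j)|$ be the characteristic map of $x_j$. We also define a refined map $\phi_j'$ with the same domain and range. On a $k$-simplex $\tau$ of the edgewise subdivision, it is given by
$$ \phi_j' = (A_\tau)_* \circ \phi_k \circ A_\tau^{-1}. $$
These formulas agree on common faces, and the maps $\phi_j'$ are compatible with the inclusions $\delta^i$. By induction on $j$, we construct $x_j$ together with a homotopy $\psi_j$ from $\phi_j$ to $\phi_j'$. The restriction of $\psi_j$ to the $i$-th face will be $\delta^i_* \psi_{j-1}$.

Suppose that this has been done below dimension $j$. Then $\phi_j$ is already defined on $\partial \Delta^j$, the map $\phi_j'$ is defined on the $(j-1)$-skeleton of the subdivision, and $\psi_j$ is defined on $\partial \Delta^j \times I$. Since $\cS(\Delta^j)$ is a Kan complex, any continuous extension of $\phi_j$ over $\Delta^j$ is homotopic, relative to the boundary, to the characteristic map of a simplex. If $j \le r+1$, the target is contractible, so we can choose $x_j$ and then $\psi_j$.

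Let $j \ge r+2$, and let $a \in \pi_{j-1} \cS(\Delta^j)$ be the class of $\phi_j$ on $\partial \Delta^j$. Because of $\psi_j$, the restriction of $\phi'_j$ to $\partial \Delta^j$ also has class $a$. On the other hand, the class of this restriction is the sum of the classes on the boundaries of the $N$ small simplices. Therefore
$$ a = \sum_{i=1}^N \epsilon_i (A_i)_* a . $$
By Lemma \ref{key}, $a=0$. So we can choose an extension $\phi_j$, and this determines $\phi_j'$.

The homotopy $\psi_j$ is now prescribed on $\partial(\Delta^j \times I)$, and it has an obstruction $b \in \pi_j \cS(\Delta^j)$. If we change $\phi_j$ by an element $c \in \pi_j \cS(\Delta^j)$, then $\phi'_j$ changes by $\sum \epsilon_i (A_i)_* c$. So $b$ changes by $\pm Dc$. By Lemma \ref{key} again, we can arrange that $b=0$. Then $\psi_j$ extends.
\end{proof}

\begin{proof}[Proof of part (2) of the main theorem] The simplex $x_j$ is a map $G^j \to N_j \cH(\Delta^j)$. Pairing it with the natural projection $G^j \to \Delta^j$ gives a map
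$$ G^j \longrightarrow N_j \cH(\Delta^j) \times \Delta^j \longrightarrow B \cH(\Delta^j). $$
By Proposition \ref{section}, these maps are compatible with face inclusions. Order the vertices of $K$, so that each simplex is identified with a standard one. We get maps $G(\sigma) \to B\cH(\sigma)$, compatible with faces.

The equivalences (\ref{zigzag}) are natural, and $G(\partial \sigma)$ is a subcomplex of $G(\sigma)$. So by induction on $\dim \sigma$, we can transfer these maps through (\ref{zigzag}), up to compatible homotopies. This gives maps $G(\sigma) \to |\cR(\sigma)|$ that are compatible with faces. Together they define a map $G(K) \to |\cR(Y)|$. Its composition with the evaluation map $|\cR(Y)| \to Y$ sends each $G(\sigma)$ into $\sigma$. So this composition is a projection for $G(K)$.

Now suppose that $F$ lifts to $K_{[r]}$. By Lemma \ref{univ} it lifts to $G(K)$, and hence to $|\cR(Y)|$. Triangulate $X$ smoothly. Since $\cR(Y)$ is a Kan complex, the lift is homotopic to a simplicial map. In other words, $F$ is homotopic to an admissible map $u: X \to Y$. Subdivide $X$ so that $u$ is $C^1$ on each simplex, and form the map $\theta$ in (\ref{theta}) using a smooth partition of unity. Near each point, $\theta$ is a smooth map into a single simplex. So $u \circ \theta$ is $C^1$, it has rank at most $r+1$, and it is homotopic to $F$.
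\end{proof}

\section{Suspensions} \label{susp}

From now on the target is a sphere, triangulated as the boundary of a simplex. In this section we prove two results about the behavior of $\rho$ under suspension.

\subsection{Many suspensions at once}

\begin{prop} \label{blowup} Let $a \in \pi_m(S^n)$ with $m>n$, and let $a'$ be its iterated suspension to $S^{n'}$. Then
$$ \rho(a') + 1 \le \left\lceil \frac{n'+2}{n+2} \right\rceil (\rho(a)+1). $$
\end{prop}

\begin{proof} Let $r = \rho(a)$, and let $t$ be the integer in brackets. Divide the vertices of $\Delta^{n'+1}$ into $n+2$ non-empty blocks of size at most $t$. The blocks span faces $\sigma_0, \dots, \sigma_{n+1}$. Let $Z$ be the quotient of $G^{n+1} \times \prod_i \sigma_i$ in which, over an open cell $e$ of $G^{n+1}$, we forget the factors $\sigma_i$ with $i \notin \ell(e)$.

The cells of $Z$ have the form $e \times \prod_{i \in \ell(e)} \tau_i$, where $\tau_i$ is a face of $\sigma_i$. We label such a cell by $\tau = \bigcup \tau_i$. This makes $Z$ a complex over $\Delta^{n'+1}$, with projection $(x, y) \mapsto \sum_i \pr(x)_i \, y_i$. The dimension of the cell exceeds $\dim \tau$ by $\dim e - \dim \ell(e)$. If $|\tau| > t(r+1)$, then $|\ell(e)| > r+1$, and so this excess is positive. Hence $Z$ is $r'$-thin, where $r'+1 = t(r+1)$.

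Lift $a$ to a map $S^m \to \partial G^{n+1}$. Since $m \ge n+1$, the lift extends to a map $B^{m+1} \to G^{n+1}$. Taking the product with the identity, we get a map $B^{m+1} \times \prod \sigma_i \to Z$. It sends the boundary into the part of $Z$ over $\partial \Delta^{n'+1}$. Its projection is the product of an extension of $a$ with the identity, followed by the map $\Delta^{n+1} \times \prod \sigma_i \to \Delta^{n'+1}$. This last map is a homeomorphism on interiors. So on the boundary we obtain a lift of $\pm a'$.
\end{proof}

\subsection{Weights}

In this subsection we assume $r \ge 2$. For $b \ge 1$, define
$$ w(b) = (r+1) \left\lfloor \frac{b-1}{r-1} \right\rfloor . $$
This function is non-decreasing, and $w(b) + w(b') \le w(b+b'-1)$. It bounds the number of vertices involved in a $b$-dimensional Whitehead product of boundaries of $(r+1)$-simplices, not counting one common vertex.

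For a finite simplicial complex $L$, let $o * L$ be the cone with apex $o$, and let $C(L) = G(o * L)$. This space is $(r-1)$-connected. For each vertex $u$ of $L$, there is a simplicial map of the cone that sends $u$ to $o$ and fixes the other vertices. It induces an idempotent self-map $e_u$ of $C(L)$. These idempotents commute.

An abelian group $A$ with an action of the $e_u$ splits as $\bigoplus_\tau A_\tau$, where $\tau$ runs over sets of vertices of $L$. On $A_\tau$ we have $e_u = 0$ for $u \in \tau$ and $e_u = 1$ for $u \notin \tau$. We say that $A$ has {\it weight at most $k$} if $A_\tau = 0$ whenever $|\tau|>k$. This property passes to invariant subgroups, quotients and extensions. The weight of $A \otimes A'$ or $\Tor(A,A')$ is at most the sum of the weights.

\begin{lemma} \label{hurewicz} Suppose that $H_b C(L)$ has weight at most $w(b)$ for all $b \ge 1$. Then $\pi_b C(L)$ has weight at most $w(b)$ for all $b \ge 2$.
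\end{lemma}

\begin{proof} We use induction on $b$. Write $\pi_c$ for $\pi_c C(L)$, and let $P$ be the functorial Postnikov section of $C(L)$ that keeps the groups $\pi_c$ with $c<b$. The relative Hurewicz theorem gives an exact sequence $H_{b+1} P \to \pi_b \to H_b C(L)$. So it suffices to bound the weight of $H_{b+1} P$.

The space $K(\pi_c, c)$ is the product of the spaces $K((\pi_c)_\tau, c)$, and the idempotents act on it by projections. A product cell of dimension $k$ involves at most $k/c$ of the factors. So for $c<b$, the group $H_k K(\pi_c,c)$ has weight at most $\lfloor k/c \rfloor w(c)$. Now apply the Serre spectral sequence to each stage of the Postnikov tower. We find that the weight of $H_{b+1} P$ is at most the largest sum
$$ w(c_1) + \dots + w(c_t), \qquad \text{where } c_i < b \text{ and } c_1 + \dots + c_t \le b+1. $$
If $t \le 1$, this is at most $w(b)$. If $t \ge 2$, it is at most $w(b+2-t) \le w(b)$.
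\end{proof}

\begin{lemma} \label{vanish} Let $\tau$ be a $j$-simplex, and let $b \ge j$. If $\pi_b C(\partial \tau)$ has weight at most $j$, then it is zero.
\end{lemma}

\begin{proof} The summand indexed by a proper face $\sigma$, possibly empty, lies in the image of $\pi_b G(o*\sigma)$. This group vanishes because $\dim (o * \sigma) \le j \le b$. The summand indexed by $\tau$ vanishes by hypothesis.
\end{proof}

\begin{lemma} \label{weights} For every $L$ and every $b \ge 2$, the groups $H_b C(L)$ and $\pi_b C(L)$ have weight at most $w(b)$.
\end{lemma}

\begin{proof} We use induction on the number of simplices of $L$. By Lemma \ref{hurewicz}, it suffices to treat homology. The image of $e_u$ is the subcomplex of cells whose labels omit $u$. So for non-empty $\tau$, the $\tau$-summand of the cellular chain complex has a basis given by the cells labelled $\tau$ or $o*\tau$. Hence the $\tau$-summand of $H_b C(L)$ is $H_b(C(\tau), C(\partial \tau))$ if $\tau$ is a simplex of $L$, and it is zero otherwise.

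Suppose that $\tau$ is a $j$-simplex with $j+1 > w(b)$. If $j \le r$, then $w(b) < r+1$. So $b \le r-1$, and $H_b C(L) = 0$.

Let $j>r$. The complex $\partial \tau$ has fewer simplices than $L$. By the inductive hypothesis and Lemma \ref{vanish}, $\pi_c C(\partial \tau) = 0$ for $j \le c \le b$. By thinness, the pair $(C(\tau), C(\partial \tau))$ is $j$-connected. For $j < c \le b$, its $c$-th relative homotopy group lies between $\pi_c G(o * \tau) = 0$ and $\pi_{c-1} C(\partial \tau) = 0$. So the pair is $b$-connected, and its $b$-th homology vanishes.
\end{proof}

\subsection{A single suspension}

\begin{prop} \label{gap} Let $r \ge 2$, and let $a \in \pi_m(S^{n-1})$ with $m \ge n$ and $\rho(a) \le r$. Suppose that there is no integer $i$ with
$$ \frac{n}{r+1} < i \le \frac{m-1}{r-1}. $$
Then the suspension of $a$ also has $\rho \le r$.
\end{prop}

\begin{proof} The hypothesis says that $w(m) \le n$. Let $\tau$ be an $n$-simplex, and lift $a$ to $G(\partial \tau)$. The sphere $\partial(o*\tau)$ is the union of the two disks $\tau$ and $o * \partial \tau$. We have $\pi_m G(\tau) = 0$ because $m \ge n$. We have $\pi_m G(o * \partial \tau) = 0$ by Lemmas \ref{weights} and \ref{vanish}. So the lift is null-homotopic over each disk. The two null-homotopies form a map $S^{m+1} \to G(\partial(o * \tau))$. Its projection sends the two hemispheres to the two disks and restricts to $a$ on the equator. So it represents the suspension of $a$, up to sign.
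\end{proof}

\section{Stable classes} \label{stable}

We first need a lower bound for the rank that grows linearly with $n$.

\begin{lemma} \label{adams} Let $F: S^m \to S^n$ be a $C^1$ map of rank at most $r$, and suppose that $n \ge t(r+1)$. Then the stable class of $F$ has Adams filtration at least $t$ at every prime.
\end{lemma}

\begin{proof} Write $S^n = \mathbb{R}^n \cup \{\infty\}$ and $\mathbb{R}^n = \mathbb{R}^{n_1} \times \dots \times \mathbb{R}^{n_t}$, with each $n_i > r$. Triangulate $S^m$ finely, and let $P$ be the union of the closed simplices that meet $F^{-1}([-1,1]^n)$. We may assume that $F$ avoids $\infty$ on $P$, and that each coordinate of $F$ varies by less than $1/4$ on each simplex of $P$. Let $F_i: P \to \mathbb{R}^{n_i}$ be the components of $F$.

Since $F_i$ has rank less than $n_i$, the image of the $n_i$-skeleton of $P$ misses a small closed ball $U_i \subset (-1/2,1/2)^{n_i}$. Let $P_i$ be the subcomplex of simplices whose images under $F_i$ miss $U_i$. Collapsing the complement of $U_i$, we get a map $g_i: P/P_i \to S^{n_i}$. The space $P/P_i$ has no $n_i$-cells, so $g_i$ is zero on reduced homology with any coefficients.

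On a simplex in the frontier of $P$, some coordinate of $F$ has absolute value greater than $3/4$ throughout. So this simplex lies in some $P_i$. Therefore the diagonal of $P$ extends by the base point to a map
$$ S^m \longrightarrow (P/P_1) \wedge \dots \wedge (P/P_t). $$
Its composition with $g_1 \wedge \dots \wedge g_t$ is $F$ followed by a collapse of degree one. The map $g_1 \wedge \dots \wedge g_t$ is a composition of $t$ maps that are zero on mod $p$ homology. So the Adams filtration is at least $t$.
\end{proof}

\begin{proof}[Proof of the theorem on stable classes] For $n \ge d+2$, there is a unique class $\alpha_{(n)} \in \pi_{n+d}(S^n)$ that stabilizes to $\alpha$. Write $\rho(n) = \rho(\alpha_{(n)})$. Define
$$ \kappa = \inf \frac{\rho(a)+1}{n+2}, $$
where the infimum runs over all $n$ and all $a \in \pi_{n+d}(S^n)$ that stabilize to $\alpha$. By Proposition \ref{blowup}, $\rho(n)/n \to \kappa$.

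Since $\alpha \ne 0$, it has finite Adams filtration $s$ at some prime. Lemma \ref{adams} gives $\rk(\alpha_{(n)}) \ge \lfloor n/(s+1) \rfloor$. By part (2) of the main theorem, $\kappa \ge 1/(s+1)$. Set $\lambda = 1/\kappa$, so that $\lambda \le s+1$. By part (1) and the definition of $\kappa$, every $a$ that stabilizes to $\alpha$ satisfies
$$ \rk(a) \ge \rho(a) \ge \frac{n+2}{\lambda} - 1. $$

For large $r$, let $n(r)$ be the least $n \ge d+2$ with $\rho(n) > r$. We have $n(r) \ge r+1$, because $\rho(n) \le n$. Since $\rho(n(r)-1) \le r < \rho(n(r))$, the ratio $n(r)/r$ tends to $\lambda$. Apply Proposition \ref{gap} with $n = n(r)$ and $m = n(r)+d-1$. Its conclusion fails, so there is an integer $i$ with
$$ \frac{n(r)}{r+1} < i \le \frac{n(r)+d-2}{r-1}. $$
Both bounds tend to $\lambda$. So $\lambda$ is an integer, and $i = \lambda$ for large $r$. The left inequality shows that $\lambda \ge 2$. The right inequality shows that $n(r) \ge \lambda(r-1) - d + 2$.

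Finally, let $n$ be large, and take $r = \lfloor (n+d-2)/\lambda \rfloor + 2$. Then $n < n(r)$, and so $\rho(n) \le r$. By part (2) of the main theorem, $\rk(\alpha_{(n)}) \le r+1 \le (n+d-2)/\lambda + 3$.
\end{proof}

\section{Periodic families} \label{periodic}

Let $W$ be a finite suspension of type $h+1$ whose reduced homology is $p$-torsion, and let $P_W$ be nullification with respect to $W$. We use three facts, due to Bousfield and Dror Farjoun.

\begin{enumerate}
\item[(a)] A $P_W$-equivalence of simply connected spaces induces an isomorphism on the periodic homotopy groups $v^{-1} [\Sigma^* V, -]$, for any $V$ and $v$ as in the theorem. (See 4.6 of \cite{B2}, or Section 3.1 of \cite{H}.)
\item[(b)] There is an integer $c$, depending only on $W$, such that $P_W K(A,i)$ is contractible for every $p$-torsion abelian group $A$ and every $i \ge c$. (See \cite{B1}.)
\item[(c)] A map is a $P_W$-equivalence if $P_W$ of its homotopy fiber is contractible. A homotopy colimit of $P_W$-equivalences is a $P_W$-equivalence. (See Chapter 1 of \cite{F}.)
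\end{enumerate}

\begin{proof}[Proof of the theorem on periodic families] Let $r = \max(c+1,3)$ and $R(p,h) = r+1$. We may assume $n>r$. Let $K = \partial \Delta^{n+1}$.

Each space $G(\sigma)$ is $(r-1)$-connected and has finitely many non-zero homotopy groups. Let $G'(\sigma)$ be its functorial localization away from $p$. The homotopy fiber of $G(\sigma) \to G'(\sigma)$ has finitely many non-zero homotopy groups. They are $p$-torsion and lie in degrees $\ge r-1$. By (b) and (c), this map is a $P_W$-equivalence.

Up to homotopy equivalence, the projection $G(K) \to K$ is the composition
$$ \hocolim_{\sigma \in K} G(\sigma) \longrightarrow \hocolim_{\sigma \in K} G'(\sigma) \longrightarrow \hocolim_{\sigma \in K} \ast . $$
All three spaces are simply connected. The first map is a $P_W$-equivalence by (c), so it induces an isomorphism on periodic homotopy groups by (a). Each $G'(\sigma)$ has the mod $p$ homology of a point. So the second map is an isomorphism on mod $p$ homology, and hence on homotopy groups with coefficients in $V$.

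Thus $G(K) \to K$ induces an isomorphism on $v^{-1}[\Sigma^* V, -]$. It follows that $f \circ v^t$ lifts to $G(K)$ for all large $t$. So does its composition with any map $S^m \to \Sigma^{te} V$. Part (2) of the main theorem finishes the proof.
\end{proof}

\begin{Cor} \label{unbounded} Let $p$ be an odd prime, and let $\alpha_t \in \pi^s_{2t(p-1)-1}$ be the elements of order $p$ constructed by Adams. Then $\lambda(\alpha_t) \to \infty$ as $t \to \infty$.
\end{Cor}

\begin{proof} For each large $n$, the Moore space $V = S^{n-1} \cup_p e^n$ carries the Adams self-map $v$. The non-zero class $\alpha_t$ is represented by the inclusion of the bottom cell, followed by $v^t$, followed by the collapse $V \to S^n$ (see \cite{A}). If $t$ is large in terms of $n$, this representative has $\rk \le R(p,1)$. The theorem on stable classes then gives $\lambda(\alpha_t) \ge (n+2)/(R(p,1)+1)$. Since $n$ is arbitrary, the corollary follows.
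\end{proof}

\section{Open problems} \label{open}

\subsection{The last unit of rank}

The main theorem leaves two possible values for the least rank. Is there a homotopy-theoretic criterion that decides between them? We also do not know whether the least $C^1$ rank always equals the least Lipschitz rank, although we have shown that they differ by at most one.

\subsection{Dilation without a Lipschitz bound}

Part (2) of the main theorem gives a sufficient condition for a class to contain maps of arbitrarily small $k$-dilation. The proof of part (1) does not apply when the Lipschitz constants are unbounded. The two problems really are different. Guth \cite{Gu} showed that the non-trivial class in $\pi_4(S^3)$ contains maps of arbitrarily small $3$-dilation, but no $C^1$ map of rank two. Is there a space that plays the role of $K_{[r]}$ in the $k$-dilation problem?

\subsection{The integer $\lambda$}

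We know that $2 \le \lambda(\alpha) \le s+1$, where $s$ is the Adams filtration, and that $\lambda$ is unbounded. For which classes is $\lambda = s+1$? Can $\lambda$ be described in terms of stable homotopy theory alone?

\end{document}
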